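\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{subsection}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{defi}[equation]{Definition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Conjecture}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\dist}{dist}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
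\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\et}{\text{\rm\'et}}

\begin{document}
\title{On mod $p$ local-global compatibility for $\GL_n(K)$ at finite level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F80, 11F33, 11G18}

\begin{abstract}
Let $K/\Q_p$ be a finite extension with ramification index $e$, and let $\Pi(\rbar)$ be the representation of $\GL_n(K)$ cut out by a Galois representation $\rbar$ in the mod $p$ automorphic forms on a definite unitary group. Suppose that $\Pi(\rbar)$ has an $(e+1)n$-deep Serre weight, in any alcove. For irreducible $\rbar$, we prove that $\rbar|_{G_K}$ is determined by the linear relations of length at most $en(n-1)+1$ between translates of vectors fixed by the first congruence subgroup. It is therefore determined by a finite-dimensional space of forms of explicit level. No ordinary, Fontaine--Laffaille, Taylor--Wiles or flatness hypothesis is made. For reducible $\rbar$ the same relations determine the semisimplification of $\rbar|_{G_K}$. We also show that the theorem fails without genericity, and that it fails for $\GL_3(\Q_p)$ if one uses only vectors fixed by the pro-$p$ Iwahori subgroup.
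\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$. The mod $p$ Langlands program asks for a natural passage from continuous representations $G_K\to\GL_n(\overline{\F}_p)$ to smooth mod $p$ representations of $\GL_n(K)$, extending the correspondence for $\GL_2(\Q_p)$. There is a candidate of global origin. Let $F$ be a CM field, $w$ a place of $F$ which is split over $F^+$ with $F_w=K$, and $\rbar:G_F\to\GL_n(\overline{\F}_p)$ an automorphic Galois representation. The Hecke eigenspace of $\rbar$ in the mod $p$ automorphic forms on a definite unitary group is an admissible representation $\Pi(\rbar)$ of $\GL_n(K)$ (see Section~\ref{ss:forms}). Park and Qian recorded the following expectation.

\begin{conj}[\cite{PQ}]\label{conj}
One can recover $\rhobar:=\rbar|_{G_K}$ from $\Pi(\rbar)$.
\end{conj}

Two methods have been applied to it. The first is due to Breuil--Diamond \cite{BD} for $\GL_2$, and was extended to $\GL_3(\Q_p)$ in \cite{HLM} and \cite{LMP}. The main theorem of \cite{PQ} treats $\GL_n(\Q_p)$ when $\rhobar$ is ordinary, maximally non-split and Fontaine--Laffaille generic, under a hypothesis on Serre weights. It finds each Fontaine--Laffaille parameter of $\rhobar$ in a linear relation between Jacobi sums of two vectors fixed by the pro-$p$ Iwahori subgroup. The strongest result obtained in this way that we know of is due to Le--Le Hung--Morra--Park--Qian \cite{LLMPQ}. They prove Conjecture~\ref{conj} when $K$ is unramified, $\rbar(G_{F(\zeta_p)})$ is adequate, and $\Pi(\rbar)$ has a $5n$-generic Serre weight in the lowest alcove, so that $\rhobar$ is Fontaine--Laffaille.

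The second method is due to Scholze \cite{Sch}, who treats $\GL_2(K)$ by $p$-adic uniformization. Liu \cite{Liu} and Liu--Qian \cite{LQ} extend it to $\GL_n(K)$ for multiplicity free $\rhobar$, under hypotheses which include flatness of completed homology over the Hecke algebra. This method takes the whole infinite-dimensional representation $\Pi(\rbar)$ as its input. As is pointed out in \cite{PQ}, it does not locate the invariants of $\rhobar$ inside $\Pi(\rbar)$.

In this paper we use the geometry of the second method to reach a conclusion of the first kind. We show that finitely many linear relations between translates of tame vectors determine $\rhobar$. The field $K$ is arbitrary, and the only local hypothesis is that $\Pi(\rbar)$ has one sufficiently deep Serre weight. We now describe the steps of the proof and then state the results.

\subsection{Local Galois side}
We replace Fontaine--Laffaille modules by mod $p$ Breuil--Kisin modules $M$ whose descent data come from a generic character $\chi$ of niveau $n$. Let $u$ be the variable, and suppose that $u^h$ kills the cokernel of Frobenius. Genericity gives a canonical map $\Phi:M/u\to M/u^{h+1}$ induced by Frobenius. The part of the Fontaine--Laffaille parameters is played by
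\[
\cR(M)=\Big\{(w,w_0,\dots,w_h)\in (M/u)^{h+2}\ \Big|\ u^hw=\sum_i u^i\Phi(w_i)\Big\}.
\]
We prove in Proposition~\ref{p:reconstruct} that $M/u$, with its descent data and the subspace $\cR(M)$, determines $M$.

\subsection{Local automorphic side}
Let $\varpi$ be a uniformizer of $K$ and $e$ the ramification index of $K$. Put $G=\GL_n(K)$, $\bK=\GL_n(\cO_K)$ and $\bK(m)=1+\varpi^m\mathrm{M}_n(\cO_K)$. For $s\geq1$ let
\[
B_s=\{g\in G\mid g\text{ and }\varpi^sg^{-1}\text{ lie in }\mathrm{M}_n(\cO_K)\}.
\]
Up to the center, these are the elements which move the base vertex of the building by at most $s$.

\begin{defi}\label{d:equiv}
Two smooth mod $p$ representations $\pi,\pi'$ of $G$ are \emph{$s$-equivalent} if there is a linear bijection $\alpha:\pi^{\bK(1)}\to\pi'^{\,\bK(1)}$ such that
\[
\sum_i g_iv_i=0\iff\sum_i g_i\alpha(v_i)=0
\]
for all finite families $g_i\in B_s$ and $v_i\in\pi^{\bK(1)}$.
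\end{defi}

The set $B_s/\bK(1)$ is finite. For admissible $\pi$, these \emph{relations of length at most $s$} thus form a finite-dimensional space.

Using the first covering of Drinfeld space, we attach to every smooth $\pi$ a space $W(\pi)$ and a subspace $\cR(\pi)\subseteq W(\pi)^{h+2}$. The construction is local. Our main local result, Theorem~\ref{t:local}, says two things. First, $(W(\pi),\cR(\pi))$ depends only on the relations of length at most $en(n-1)+1$ in $\pi$. Second, if $\pi$ is the space of smooth functions on $\Gamma\backslash G$ for a small cocompact lattice $\Gamma$, then $(W(\pi),\cR(\pi))=(M/u,\cR(M))$, where $M$ is the $\chi$-part of the middle prismatic cohomology of the quotient of the covering by $\Gamma$.

The reason for the bound is as follows. Modulo $u$, the $\chi$-part of the prismatic complex is a direct sum over the vertices of the building. Modulo $u^{h+1}$ it is an extension of at most $en(n-1)+1$ such sums, and each extension links only neighboring vertices.

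\subsection{Mod $p$ local-global compatibility}
A Serre weight $F(\lambda)$, with $\lambda=(\lambda_i)_i$ indexed by the embeddings of the residue field, is \emph{$\delta$-deep} if $\langle\lambda_i+\eta,\beta^\vee\rangle$ is at distance $>\delta$ from $p\Z$ for every $i$ and every root $\beta$. Here $\eta=(n-1,\dots,1,0)$. In the next theorem $\rbar$ and $\rbar'$ are semisimple. They may come from different CM fields, unitary groups, levels and coefficients.

\begin{theo}[Theorem~\ref{t:main}]\label{t:intro}
Let $n\geq2$. Assume that $\Pi(\rbar)|_{\bK}$ contains an $(e+1)n$-deep Serre weight, and that $\Pi(\rbar)$ and $\Pi(\rbar')$ are $(en(n-1)+1)$-equivalent.

Then $\rhobar^{\mathrm{ss}}\cong\rhobar'^{\,\mathrm{ss}}$. If $\rbar$ and $\rbar'$ are irreducible, then $\rhobar\cong\rhobar'$.
\end{theo}

In particular $\rhobar$ is determined by the forms of level $\bK(en(n-1)+2)$, with the partially defined action of $G$ on them (Corollary~\ref{c:level}). For unramified $K$ the hypothesis asks for a $2n$-deep weight in any alcove. So Theorem~\ref{t:intro} contains the result of \cite{LLMPQ} quoted above, removes its Taylor--Wiles hypothesis, and applies to representations which are not Fontaine--Laffaille.

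One might hope to drop genericity, or to use only vectors fixed by the pro-$p$ Iwahori subgroup $I(1)$, as in \cite{PQ}. Neither is possible.

\begin{theo}[Propositions~\ref{p:ex1} and \ref{p:ex2}]
Let $K=\Q_p$. In each of the following cases there are absolutely irreducible automorphic $\rbar,\rbar'$ with $\rhobar\not\cong\rhobar'$, such that $\Pi(\rbar)^H$ and $\Pi(\rbar')^H$ generate isomorphic representations of $G$.
\begin{enumerate}
\item $n=2$, $p\geq5$ and $H=\bK(1)$.
\item $n=3$, $p$ is large and $H=I(1)$. Here $\rhobar,\rhobar'$ are ordinary and maximally non-split, and $\Pi(\rbar),\Pi(\rbar')$ have $6$-deep Serre weights.
\end{enumerate}
\end{theo}

By (2), no identity between translates of $I(1)$-fixed vectors can recover all generic ordinary $\rhobar$ outside the Fontaine--Laffaille range. We do not know the least length for which Theorem~\ref{t:intro} holds, or whether some explicit finite level suffices without genericity. Our relations are defined cohomologically, and we do not give closed formulas for them.

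\subsection{Notation}
Let $k$ be the residue field of $K$, of cardinality $q=p^f$, and $k_n\subset\kbar$ its extension of degree $n$. We put
\[
d=n-1,\qquad N=q^n-1,\qquad h=edN,\qquad s_0=edn+1 .
\]
We write $\breve K$ for the completed maximal unramified extension of $K$, $C$ for the completed algebraic closure, $W_K\subset G_K$ for the Weil group, and $\omega$ for the mod $p$ cyclotomic character. The coefficient ring $\cO$ is the ring of integers of a sufficiently large finite extension of $\Q_p$, with residue field $\F$. Enlarging $\F$ affects neither the hypotheses nor the conclusions of our theorems. Quotients of complexes by powers of $u$ are derived quotients.

\section{Integral $p$-adic Hodge theory: preliminary}
This section collects known results in the form in which we use them.

\subsection{\'Etale $\varphi$-modules with descent data}\label{ss:phi}
Let $L=\breve K(\varpi_L)$ with $\varpi_L^N=\varpi$, and $\mu=\Gal(L/\breve K)$. Let $\cW$ be the group of automorphisms of $L$ generated by $\mu$ and by the lift of the Frobenius of $\breve K/K$ which fixes $\varpi_L$. Put $\fS=W(\kbar)[[u]]$. The minimal polynomial $E$ of $\varpi_L$ lies in $W(k)[u^N]$, and $E\equiv u^{eN}$ modulo $p$. The action of $\cW$ on $\cO_L=\fS/E$ lifts to $\fS$ by $\tau(u)=(\tau(\varpi_L)/\varpi_L)u$. It commutes with the Frobenius $\varphi$ of $\fS$, for which $\varphi(u)=u^p$.

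Let $R=\kbar\otimes_{\F_p}\F=\prod_{\iota:\F\to\kbar}\kbar$, so that $\fS\otimes_{\Z_p}\F=R[[u]]$. An $R[[u]]$-module with a semilinear action of $\mu$ decomposes as $M=\bigoplus M_{\iota,a}$, with $a\in\Z/N$. Here $M_{\iota,a}$ is the part of the $\iota$-component on which $\tau\in\mu$ acts by $(\tau(\varpi_L)/\varpi_L)^a\in\kbar$. We call $(\iota,a)$ the \emph{degree}. Multiplication by $u$ raises $a$ by $1$.

Fix compatible $p$-power roots of $\varpi_L$. They give an embedding $\kbar[[u]]\subset\cO_C^\flat$ and a field $K_\infty=K(\varpi^{1/p^\infty})$. Let $M$ be a finite free $R[[u]]$-module with a semilinear action of $\cW$ and an equivariant linear injection $\varphi:\varphi^*M\to M$. Then
\[
T(M)=(M\otimes_{\kbar[[u]]}C^\flat)^{\varphi=1}
\]
is an $\F$-representation of $W_{K_\infty}$ whose dimension is the rank of $M$. By Fontaine's theory \cite{Fon}, $T$ is exact and is fully faithful as a functor of $M[1/u]$. Subrepresentations of $T(M)$ correspond to saturated submodules stable under $\varphi$ and $\cW$. Multiplying $\varphi$ by $cu^{eN}$, for a suitable $c\in k^\times$, twists $T(M)$ by $\omega^{-1}$.

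Irreducible $\F$-representations of $G_K$ are tame, and $K_\infty/K$ is totally wildly ramified. They therefore stay irreducible and pairwise non-isomorphic on $W_{K_\infty}$.

\subsection{Logarithmic prismatic cohomology}\label{ss:prism}
Let $\fY$ be a quasi-compact separated fs log formal scheme, log smooth of relative dimension $d$ over $(\cO_L,\varpi_L^{\mathbf N})$. Assume that its special fiber is reduced and that its log structure is trivial on the generic fiber. Then $\fY$ is saturated over $\cO_L$, so its reduction modulo $p$ is of Cartier type \cite{Tsu}. Let $R\Gamma_\Delta(\fY)$ be its log prismatic cohomology \cite{Kos} over $(\fS,(E),u^{\mathbf N})$, tensored over $\Z_p$ with $\F$. This is a derived $u$-complete complex of $R[[u]]$-modules with a Frobenius, and it is a Zariski sheaf in $\fY$.

\begin{theo}[\cite{KY}, Theorem 2]\label{t:KY}
The following hold functorially in $\fY$.
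\begin{enumerate}
\item There is an isomorphism $R\Gamma_\Delta(\fY)/u\cong R\Gamma_{\mathrm{logdR}}(\fY_{\kbar})\otimes_{\F_p}\F$, semilinear for the Frobenius of $\kbar$.
\item There is a map $\psi:R\Gamma_\Delta(\fY)\to\varphi^*R\Gamma_\Delta(\fY)$ with $\varphi\psi=u^h$ and $\psi\varphi=u^h$.
\item $R\Gamma_{\et}(\fY_C,\F)\cong\big((R\Gamma_\Delta(\fY)\widehat\otimes_{\kbar[[u]]}\cO_C^\flat)[1/u]\big)^{\varphi=1}$.
\end{enumerate}
\end{theo}

Part (1) is the de Rham comparison, and (3) combines base change with the \'etale comparison. Part (2) comes from the identification of the Frobenius twist with $L\eta_E$ on affines, where the prismatic complex lies in degrees $[0,d]$, together with \cite[Lemma 6.9]{BMS}. The constructions are also functorial in the base log prism. They are thus compatible with isomorphisms which cover elements of $\cW$.

\section{Local Galois side}
In this section we study Breuil--Kisin modules with generic descent data, and show how to recover a Galois representation from finitely many relations in such a module.

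\subsection{Kisin modules of generic type}
Let $\chi:k_n^\times\to\F^\times$ be a character. Define $b_\iota\in\Z/N$ by $\iota(\chi(x))=x^{b_\iota}$, and put
\[
A_\iota=\{-b_\iota q^t\mid t\in\Z/n\}\subset\Z/N .
\]
The $b_\iota$ form one orbit under multiplication by $p$. Let $\gamma$ be the least positive integer which is congruent modulo $N$ to $a-a'$ for some $\iota$ and some $a,a'\in A_\iota$.

\begin{defi}
The character $\chi$ is \emph{generic} if $|A_\iota|=n$ and $(p-1)\gamma>enN$.
\end{defi}

If $\chi$ is generic then so is $\chi^{-1}$, and $p>n$. \emph{From now on $\chi$ is generic.} An $R[\mu]$-module is \emph{of type $\chi$} if every degree $(\iota,a)$ which occurs in it has $a\in A_\iota$.

\begin{defi}
A \emph{Kisin module} is a module $M$ as in Section~\ref{ss:phi} such that $M/u$ is of type $\chi$ and $u^{enN}$ kills the cokernel of $\varphi$. It has \emph{height $\leq h$} if $u^h$ kills this cokernel.
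\end{defi}

Saturated stable submodules of a Kisin module, and the quotients by them, are Kisin modules with the same bound on the height. The next lemma combines the grading with a familiar bound on $u$-torsion, used for example in \cite{Min}.

\begin{lemm}\label{l:torsion}
Let $M$ be a finitely generated $R[[u]]$-module with a semilinear action of $\mu$ and a linear map $\varphi:\varphi^*M\to M$ whose kernel is killed by $u^{enN}$. If $M/u$ and $\Tor_1^{R[[u]]}(M,R)$ are of type $\chi$, then $M$ has no $u$-torsion.
\end{lemm}

\begin{proof}
Each component $M_\iota$ is a direct sum of cyclic modules with homogeneous generators. A summand $\kbar[[u]]/u^\ell$ generated in degree $a$ contributes the degree $a$ to $M/u$ and the degree $a+\ell$ to $\Tor_1$. Hence $\ell\geq\gamma$. Suppose that there is such a summand, and take $\ell$ maximal. Then $\varphi^*M$ has an element which is killed by $u^{p\ell}$ and by no smaller power. Its image in $M$ is killed by $u^\ell$. So $p\ell\leq\ell+enN$, contradicting genericity.
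\end{proof}

\begin{lemm}\label{l:strict}
Let $M,M'$ be Kisin modules.
\begin{enumerate}
\item A morphism $\theta:M\to M'$ has torsion free cokernel. Hence $(\ker\theta)/u=\ker(\theta\bmod u)$.
\item A morphism $\theta:M[1/u]\to M'[1/u]$ sends $M$ into $M'$. Hence $T(M)$ determines $M$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Let $I$ be the image of $\theta$ and $Q=M'/I$. Then $Q/u$ and $\Tor_1(Q,R)\subseteq I/u$ are of type $\chi$. By the snake lemma, the kernel of $\varphi$ on $\varphi^*Q$ embeds in the cokernel of $\varphi$ on $I$, which is killed by $u^{enN}$. Apply Lemma~\ref{l:torsion}.

(2) Let $\ell\geq0$ be minimal with $u^\ell\theta(M)\subseteq M'$, and suppose that $\ell>0$. Then $u^\ell\theta$ induces a non-zero map $M/u\to M'/u$ which raises degrees by $\ell$, so $\ell\geq\gamma$. Comparing poles in $\varphi^*\theta=\varphi^{-1}\theta\varphi$ gives $p\ell\leq\ell+enN$, a contradiction.
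\end{proof}

\begin{lemm}\label{l:multfree}
Let $M\neq0$ be a Kisin module of height $\leq h$ such that the spaces $(M/u)_{\iota,a}$ with $a\in A_\iota$ all have the same dimension $m$. Let $\rho$ be an $n$-dimensional representation of $G_K$, with Jordan--H\"older factors $\rho_1,\dots,\rho_r$, such that $T(M)^{\mathrm{ss}}\cong(\rho^{\mathrm{ss}})^{\oplus m}$ on $W_{K_\infty}$.
\begin{enumerate}
\item The $\rho_i$ are pairwise non-isomorphic, and $\rho_i\not\cong\rho_j\otimes\omega$ for all $i,j$.
\item Let $M'$ be a saturated Kisin submodule of a sum of copies of $M$. If $(M'/u)_{\iota,a}\neq0$ for all $\iota$ and all $a\in A_\iota$, then every $\rho_i$ occurs in $T(M')$.
\end{enumerate}
\end{lemm}

\begin{proof}
Each $\rho_i$ is $T(M_i)$ for a subquotient $M_i$ of $M$, which is unique up to isomorphism by Lemma~\ref{l:strict}. Thus $M$ has a filtration in which each of $M_1,\dots,M_r$ appears $m$ times. It follows that each degree $(\iota,a)$ with $a\in A_\iota$ occurs exactly once in $\bigoplus_iM_i/u$. The $M_i/u$ therefore have disjoint non-empty sets of degrees. This proves (2) and the first claim of (1).

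Suppose that $\rho_j\cong\rho_i\otimes\omega^{-1}$. Multiplying the Frobenius of $M_i$ by $cu^{eN}$ gives a Kisin module, because $h+eN=enN$. By Lemma~\ref{l:strict} it is isomorphic to $M_j$. Comparing degrees gives $i=j$. Comparing the lengths of the cokernels of $\varphi$ then gives a contradiction.
\end{proof}

\subsection{Frobenius relations}\label{ss:relations}
Let $M$ be a Kisin module of height $\leq h$. If $a\in A_\iota$, then $a-i\notin A_\iota$ for $0<i<\gamma$. Hence $(M/u^\gamma)_{\iota,a}\to(M/u)_{\iota,a}$ is bijective. The inverses give a canonical $R$-linear section $\mathsf s:M/u\to M/u^\gamma$. Since $p\gamma>h$, we can define
\[
\Phi:M/u\xrightarrow{\ \mathsf s\ }M/u^\gamma\xrightarrow{\ \varphi\ }M/u^{p\gamma}\longrightarrow M/u^{h+1}.
\]
This map is $\F$-linear. Multiplication by $u^h$ gives another map $M/u\to M/u^{h+1}$. We set
\[
\cR(M)=\Big\{(w,w_0,\dots,w_h)\in(M/u)^{h+2}\ \Big|\ u^hw=\sum_{i=0}^hu^i\Phi(w_i)\Big\}.
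\]
The next proof is a successive approximation, of the kind used for Kisin modules with generic descent data in \cite{LLLM18}.

\begin{prop}\label{p:reconstruct}
Let $M,M'$ be Kisin modules of height $\leq h$. Let $\beta:M/u\to M'/u$ be a $\cW$-equivariant $R$-linear isomorphism which carries $\cR(M)$ into $\cR(M')$. Then $\beta$ lifts to an isomorphism of Kisin modules.
\end{prop}

\begin{proof}
Let $\mathcal H$ be the set of $\mu$-equivariant $R[[u]]$-linear lifts $\theta:M\to M'$ of $\beta$. It is non-empty and $u$-adically complete, and its elements are bijective. They satisfy $\theta\mathsf s=\mathsf s\beta$, so any two of them agree modulo $u^\gamma$. For $\theta\in\mathcal H$ put
\[
\theta^\sharp=\varphi\circ\varphi^*\theta\circ\varphi^{-1}:M\to M'[1/u].
\]

We claim that $\theta^\sharp\in\mathcal H$. Let $m\in M$ have image $w\in M/u$, and let $m^*=\varphi^{-1}(u^hm)\in\varphi^*M$. As $\varphi$ is bijective on $R$, we can write $m^*\equiv\sum_{i=0}^hu^i\otimes\mathsf s(w_i)$ modulo $u^{h+1}$. Then $(w,w_0,\dots,w_h)\in\cR(M)$, and so
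\[
u^h\theta^\sharp(m)=\varphi\big(\varphi^*\theta(m^*)\big)\equiv\sum_iu^i\Phi(\beta w_i)=u^h\beta(w)\pmod{u^{h+1}M'}.
\]
This proves the claim.

If $\theta_1\equiv\theta_2$ modulo $u^\ell$ with $\ell\geq\gamma$, then $\theta_1^\sharp\equiv\theta_2^\sharp$ modulo $u^{p\ell-h}$, and $p\ell-h>\ell$. So $\sharp$ has a unique fixed point in $\mathcal H$, and this point commutes with $\varphi$. The group $\cW$ acts on $\mathcal H$ by conjugation and commutes with $\sharp$. By uniqueness, the fixed point is $\cW$-equivariant.
\end{proof}

\subsection{Two lemmas on Galois representations}
The first lemma is a standard way of returning from $K_\infty$ to $K$.

\begin{lemm}\label{l:restrict}
Let $V$ be a finite-dimensional $\F$-representation of $G_K$ of which $\omega$ is not a Jordan--H\"older factor. Then $V^{W_{K_\infty}}=V^{G_K}$.
\end{lemm}

\begin{proof}
Put $K_m=K(\varpi^{1/p^m})$. A vector $v\in V^{W_{K_\infty}}$ is fixed by some $G_{K_m}$. If $m>0$, it defines a $G_{K_{m-1}}$-equivariant map $P\to V$, where $P$ is the permutation module on the $p$-th roots of $\varpi^{1/p^{m-1}}$. The Galois group acts transitively on these $p$ roots by affine maps, so its image contains the translations. Hence $P$ is uniserial, and its augmentation submodule has cosocle $\omega$. But $\omega$ is not a factor of $V|_{G_{K_{m-1}}}$. So the map kills this submodule, and $v$ is fixed by $G_{K_{m-1}}$. We conclude by induction.
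\end{proof}

The use of multiplicity freeness to recover $\rhobar$ from a larger module goes back to \cite{LQ}. We need it in the following form.

\begin{lemm}\label{l:extension}
Let $\rho,\rho'$ have the same multiplicity free semisimplification. Suppose that a representation $T\neq0$ is a successive extension of copies of $\rho$, and also of copies of $\rho'$. Then $\rho\cong\rho'$.
\end{lemm}

\begin{proof}
Let $J$ be the set of Jordan--H\"older factors of $\rho$. Call a subset of $J$ $\rho$-closed if it is the set of factors of a subrepresentation of $\rho$. Such sets are stable under unions and intersections. A subrepresentation of $\rho'\subseteq T$ is filtered by subrepresentations of $\rho$, so $\rho'$-closed sets are $\rho$-closed. By symmetry the two notions agree.

The minimal non-empty closed sets $J_c$ with closed complement form a partition of $J$. They give decompositions $\rho=\bigoplus\rho_c$ and $\rho'=\bigoplus\rho'_c$. Since $\rho'_c\subseteq T$, there is a non-zero map $\rho'_c\to\rho$, and it lands in $\rho_c$. The sets of factors of its kernel and image are closed and are complementary in $J_c$. By minimality the kernel is zero. Hence $\rho'_c\cong\rho_c$.
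\end{proof}

\section{Local automorphic side}
In this section we construct $W(\pi)$ and $\cR(\pi)$. The main result is Theorem~\ref{t:local}. Integral $p$-adic Hodge theory was applied to Drinfeld space itself in \cite{CDN}; here we apply it to the first covering.

\subsection{The first Drinfeld covering}
Let $\fM$ be Drinfeld's moduli space of special formal $\cO_D$-modules over $\cO_{\breve K}$, where $D$ is the division algebra over $K$ of invariant $1/n$ (see \cite{Dri} and \cite[Chapter 3]{RZ}). It is a disjoint union, indexed by $\Z$, of copies of the standard semistable model of Drinfeld space of dimension $d$. Let $\cM_1$ be the covering of its generic fiber of level $1+\fm_D$, which is a $k_n^\times$-torsor. Both spaces carry an action of $G$ and a Weil descent datum. These commute with each other and with $k_n^\times$. We use the following facts.

\begin{itemize}
\item[(D1)] The irreducible components $Y_x$, $x\in\cV$, of the special fiber of $\fM$ are smooth and projective. The dual complex of each connected component of $\fM$ is the building of $\mathrm{PGL}_n(K)$, and its generic fiber is an increasing union of affinoids. The stabilizer $\bK_x$ of $x$ is the maximal compact subgroup of $G$ which fixes the corresponding vertex.
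\item[(D2)] The space $\fM$ is covered by charts indexed by the chambers, and $G$ permutes them transitively. Each chart is open in $\operatorname{Spf}\cO_{\breve K}\langle z_0,\dots,z_d\rangle/(z_0\cdots z_d-\varpi)$. Over it $\cM_1$ is given by
\[
y^N=\epsilon\prod_{j=0}^dz_j^{q^j},
\]
where $\epsilon$ is a unit and $k_n^\times$ acts on $y$ by the Teichm\"uller character. This follows by elimination from the Raynaud equations in \cite[Introduction]{Jun}.
\item[(D3)] After base change to $L$, the part of $\cM_1$ over the open stratum of $Y_x$ has good reduction. The reduction is the Deligne--Lusztig variety of the Coxeter torus, with its action of $\bK_x/\bK_x(1)\times k_n^\times$ \cite{Wan}.
\end{itemize}

We write $\dist$ for the graph distance on $\cV$; it is infinite between different connected components. Define $t(x)\in\Z/n$ by the condition that $y^N$ has order $q^{t(x)}$ modulo $N$ along $Y_x$. This does not depend on the chart. By (D2), adjacent vertices have different labels, and the fibers of $t$ are the $G$-orbits in $\cV$.

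Let $\nu:\fY\to\fM$ be the normalization of $\fM$ in $\cM_1\otimes_{\breve K}L$, with the log structure given by its special fiber. It has an action of $G\times k_n^\times\times\cW$. By (D2) it is Kummer \'etale over $\fM$, hence log smooth over $\cO_L$. Its special fiber is generically \'etale over that of $\fM$. As $\fY$ is normal, this fiber is reduced. So Section~\ref{ss:prism} applies, and we define a complex of Zariski sheaves $\Delta$ on $\fM$ by
\[
R\Gamma(U,\Delta)=R\Gamma_\Delta(\nu^{-1}U)^\chi
\]
for quasi-compact $U$. The superscript denotes the summand on which $k_n^\times$ acts by $\chi$.

\begin{lemm}\label{l:split}
There is a canonical decomposition $\Delta/u=\bigoplus_{x\in\cV}\cK_x$ with the following properties.
\begin{enumerate}
\item $\cK_x$ is supported on $Y_x$, and its $\iota$-component is purely of degree $(\iota,-b_\iota q^{t(x)})$.
\item The groups $H^i(Y_x,\cK_x)$ are finite over $R$, and $\bK_x(1)$ acts trivially on them.
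\item In the Grothendieck group of $\kbar[\bK_x/\bK_x(1)]$ we have
\[
\sum_i(-1)^{d-i}[H^i(Y_x,\cK_x)_\iota]=[\overline\Theta_\chi^{\,\vee}\otimes_{\F,\iota}\kbar].
\]
Here $\overline\Theta_\chi$ is the reduction of the cuspidal representation of $\GL_n(k)$ attached to the Teichm\"uller lift of $\chi^{\pm1}$, and the sign depends only on conventions.
\end{enumerate}
\end{lemm}

\begin{proof}
Under $\mu\times k_n^\times$ we have $\nu_*\cO_\fY=\bigoplus_{a,b\in\Z/N}\cL_{a,b}$. An eigenfunction is integral if and only if its $N$-th power is. So on a chart $\cL_{a,b}$ is free on
\[
\varpi_L^a\,y^b\prod_jz_j^{-\lfloor(a+bq^j)/N\rfloor}.
\]
Multiplication by $\varpi_L$ sends the generator of $\cL_{a-1,b}$ to the generator of $\cL_{a,b}$ times the product of those $z_j$ for which $N$ divides $a+bq^j$. Hence the $(a,b)$-part of $\nu_*\cO_\fY/\varpi_L$ is the restriction of $\cL_{a,b}$ to the union of the $Y_x$ with $a=-bq^{t(x)}$.

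For $b=b_\iota$ the classes $bq^t$ are distinct, so this union is disjoint. The log differentials of $\fY$ are pulled back from $\fM$. The $b$-part of the log de Rham complex of the special fiber is therefore the direct sum over $x$ of the complexes
\[
\Omega^\bullet_{Y_x}(\log)\otimes\cL_{-bq^{t(x)},\,b}\,.
\]
The semilinear isomorphism of Theorem~\ref{t:KY}(1) multiplies both $a$ and $b$ by $p$. This gives the decomposition and (1).

The displayed complex consists of vector bundles on the projective variety $Y_x$. On the open stratum it is the $b$-part of the de Rham complex of the Deligne--Lusztig variety in (D3). This gives (2). By \cite{GK}, the equivariant Euler characteristic of this log de Rham complex is the reduction modulo $p$ of the corresponding Deligne--Lusztig character. This gives (3).
\end{proof}

\subsection{Concentration in the middle degree}
We call a right $G$-space $\cS=\coprod_i\Gamma_i\backslash G$ \emph{small} if the union is finite, the $\Gamma_i$ are discrete and cocompact, and $\dist(x,gx)>2$ for all $x\in\cV$ and $1\neq g\in\Gamma_i$. Such spaces exist (see Section~\ref{ss:shimura}). Fix one, and put
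\[
\fX=\cS\times^G\fM,\qquad X=\cS\times^G\cM_1,\qquad\cA=C^\infty(\cS,\F).
\]
Then $\fX$ is proper and $X$ is a smooth projective variety \cite{Mus}. Each $z\in\cS$ gives a local isomorphism $i_z:\fM\to\fX$. The covering $\fY$ and the complex $\Delta$ descend to $\fX$. By Lemma~\ref{l:split},
\begin{equation}\label{e:modu}
H^i(\fX,\Delta/u)=\Big(\prod_{x\in\cV}H^i(Y_x,\cK_x)\otimes_\F\cA\Big)^G,
\end{equation}
where the pullback of $(w_x)_x$ along $i_z$ is $(w_x(z))_x$.

\begin{prop}\label{p:middle}
For $i\neq d$ we have $H^i(Y_x,\cK_x)=0$, $H^i(\fX,\Delta)=0$ and $H^i_{\et}(X_C,\F)^\chi=0$. Moreover, $M_\cS:=H^d(\fX,\Delta)$ is a Kisin module of height $\leq h$, and $T(M_\cS)=H^d_{\et}(X_C,\F)^\chi$.
\end{prop}

\begin{proof}
The modules $M^i=H^i(\fX,\Delta)$ are finitely generated, by completeness and \eqref{e:modu}. There are exact sequences
\[
0\to M^i/u\to H^i(\fX,\Delta/u)\to\Tor_1(M^{i+1},R)\to0
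\]
whose middle terms are of type $\chi$. By Theorem~\ref{t:KY}(2) and Lemma~\ref{l:torsion}, every $M^i$ is torsion free. So $M^i$ is a Kisin module of height $\leq h$, and $M^i/u=H^i(\fX,\Delta/u)$. Theorem~\ref{t:KY}(3) gives $T(M^i)=H^i_{\et}(X_C,\F)^\chi$.

Let $i>d$, let $z\in\cS$, and let $U\subset\fM$ be a quasi-compact open. By (D1), the generic fiber of $\nu^{-1}U$ lies in a smooth affinoid of dimension $d$. Over $C$ such an affinoid has no $\F_p$-cohomology in degree $i$. Indeed, by Elkik's algebraization theorem \cite{Elk} and the comparison theorems of Huber and Fujiwara--Gabber (see \cite[\S6]{BM}), its cohomology is a colimit of the cohomology of affine varieties of dimension at most $d$ over $C$. So $H^i_{\et}(X_C,\F)$ pulls back to zero over $U$.

The space $T(M^i)$ spans $M^i\otimes C^\flat$. By Theorem~\ref{t:KY}(3), the pullback map
\[
M^i\otimes C^\flat\to H^i\big(R\Gamma(U,\Delta)\widehat\otimes\cO_C^\flat\big)[1/u]
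\]
is therefore zero. Since $\kbar[[u]]$ is a direct summand of the module $\cO_C^\flat$, the image $Q$ of $i_z^*:M^i\to H^i(U,\Delta)$ is torsion.

We now apply Lemma~\ref{l:torsion} to $Q$. The module $Q/u$ is a quotient of $M^i/u$. The module $\Tor_1(Q,R)$ embeds in $\Tor_1(H^i(U,\Delta),R)$, which is a quotient of $H^{i-1}(U,\Delta/u)$. So both are of type $\chi$. The kernel of $\varphi$ on $\varphi^*Q\subseteq\varphi^*H^i(U,\Delta)$ is killed by $u^h$. Hence $Q$ is torsion free, and so $Q=0$.

It follows that $i_z^*:H^i(\fX,\Delta/u)=M^i/u\to H^i(U,\Delta/u)$ is zero. If $U$ contains $Y_x$, then by \eqref{e:modu} the projection of this map to the summand $H^i(Y_x,\cK_x)$ is surjective. So $H^i(Y_x,\cK_x)=0$ for all $x$, and $M^i=0$.

The same holds for $\chi^{-1}$. Poincar\'e duality on $X_C$ now gives $T(M^i)=0$ for $i<d$. Hence $M^i=0$, and $H^i(Y_x,\cK_x)=0$ by \eqref{e:modu}.
\end{proof}

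\subsection{Relations of bounded length}
Put $\sigma_x=H^d(Y_x,\cK_x)$. For a smooth $\F$-representation $\pi$ of $G$ we define
\[
W(\pi)=\Big(\prod_{x\in\cV}\sigma_x\otimes_\F\pi\Big)^G .
\]
This is an $R$-module with a semilinear action of $\cW$, and it is left exact in $\pi$. By Lemma~\ref{l:split}(2), the $x$-component of an element of $W(\pi)$ lies in $\sigma_x\otimes\pi^{\bK_x(1)}$. By Proposition~\ref{p:middle} we have $M_\cS/u=W(\cA)$ and $M_\cS/u^{h+1}=H^d(\fX,\Delta/u^{h+1})$.

For $x\in\cV$ and $r\geq0$, let $U_r(x)\subset\fM$ be the complement of the $Y_{x'}$ with $\dist(x,x')>r$. It is a quasi-compact open. If $\dist(x,x')\leq r$, then $Y_{x'}\subset U_{r+1}(x)$.

\begin{lemm}\label{l:detect}
Let $c\in H^d(\fX,\Delta/u^{h+1})$. If $i_z^*c$ vanishes on $U_{s_0}(x)$ for all $z\in\cS$ and $x\in\cV$, then $c=0$.
\end{lemm}

\begin{proof}
We may assume that $c$ has a single degree $(\iota,a)$. Let $\cC=(\Delta/u^{h+1})_{\iota,a}$. The graded pieces of its $u$-adic filtration are the $(\Delta/u)_{\iota,a-i}$ for $0\leq i\leq edN$. They vanish unless $a-i\in A_\iota$, and this happens for at most $edn+1=s_0$ values of $i$. So there is a tower
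\[
\cC=\cC_{s_0}\to\cdots\to\cC_1\to\cC_0=0
\]
in which the fiber $\mathcal G_j$ of $\cC_j\to\cC_{j-1}$ is a direct sum of complexes $(\cK_{x'})_\iota$.

Fix $x$ and write $U_r=U_r(x)$. We claim that the restriction map
\begin{equation}\label{e:zero}
H^{d-1}(U_{r+j},\cC_j)\to H^{d-1}(U_r,\cC_j)
\end{equation}
is zero. By induction on $j$, it suffices to show that $H^{d-1}(U_{r+1},\cK_{x'})\to H^{d-1}(U_r,\cK_{x'})$ is zero for each $x'$. If $\dist(x,x')>r$, the target is zero. Otherwise the source is $H^{d-1}(Y_{x'},\cK_{x'})$, which is zero by Proposition~\ref{p:middle}.

Suppose that $c\neq0$. Let $j$ be minimal such that the image of $c$ in $H^d(\fX,\cC_j)$ is non-zero. This image comes from a non-zero class $c'\in H^d(\fX,\mathcal G_j)$. Choose $z$ and $x$ such that $i_z^*c'$ has a non-zero component in $\sigma_x$. Since $i_z^*c$ vanishes on $U_{s_0}$, the restriction of $i_z^*c'$ to $U_{s_0}$ is the boundary of a class in $H^{d-1}(U_{s_0},\cC_{j-1})$. By \eqref{e:zero} that class vanishes on $U_1$, because $j\leq s_0$. So $i_z^*c'$ vanishes on $U_1$. But $U_1$ contains $Y_x$, which contradicts the choice of $x$.
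\end{proof}

The construction of $\mathsf s$ and $\Phi$ in Section~\ref{ss:relations} used only the degrees of the graded pieces. By Lemma~\ref{l:split}(1) it applies to $R\Gamma(U,\Delta)$ for every quasi-compact open $U$ of $\fM$ or of $\fX$. It gives $\F$-linear maps
\[
\Phi:H^d(U,\Delta/u)\to H^d(U,\Delta/u^{h+1})
\]
which commute with restriction and with the $i_z^*$. Put $H_x=H^d(U_{s_0}(x),\Delta/u^{h+1})$. Restricting classes of $\sigma_{x'}$ to $U_{s_0}(x)$, we obtain $\F$-linear maps
\[
\Psi_{x,x'}:\sigma_{x'}^{h+2}\to H_x,\qquad(w,w_0,\dots,w_h)\mapsto u^hw-\sum_iu^i\Phi(w_i).
\]
They do not involve $\cS$, and they vanish if $\dist(x,x')>s_0$.

\begin{defi}
Let $\cR(\pi)$ be the set of $\underline w=(\underline w_{x'})_{x'}\in W(\pi)^{h+2}$ such that for every $x\in\cV$
\begin{equation}\label{e:relation}
\sum_{\dist(x,x')\leq s_0}(\Psi_{x,x'}\otimes1)(\underline w_{x'})=0\quad\text{in }H_x\otimes_\F\pi .
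\end{equation}
\end{defi}

The formation of $\cR$ commutes with finite direct sums. If $\pi'\subseteq\pi$, then $\cR(\pi')=\cR(\pi)\cap W(\pi')^{h+2}$.

\begin{theo}\label{t:local}
Assume that $\chi$ is generic.
\begin{enumerate}
\item For every small $\cS$, the equality $M_\cS/u=W(\cA)$ identifies $\cR(M_\cS)$ with $\cR(\cA)$.
\item An $s_0$-equivalence between $\pi$ and $\pi'$ induces a $\cW$-equivariant $R$-linear isomorphism $W(\pi)\to W(\pi')$ which carries $\cR(\pi)$ onto $\cR(\pi')$.
\end{enumerate}
\end{theo}

\begin{proof}
(1) Given $\underline w=(w,w_0,\dots,w_h)$, put $c=u^hw-\sum_iu^i\Phi(w_i)\in H^d(\fX,\Delta/u^{h+1})$. The left side of \eqref{e:relation} is a function on $\cS$ with values in $H_x$. Its value at $z$ is the restriction of $i_z^*c$ to $U_{s_0}(x)$. So (1) follows from Lemma~\ref{l:detect}.

(2) Let $\alpha$ be as in Definition~\ref{d:equiv}. The set $B_{s_0}$ contains $\bK$ and the scalar $\varpi$. The relations $g\cdot v-1\cdot(gv)=0$ then show that $\alpha$ commutes with $K^\times\bK$, which is the normalizer of $\bK$. If $\bK_x=g\bK g^{-1}$, the map
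\[
\alpha_x=g\alpha g^{-1}:\pi^{\bK_x(1)}\to\pi'^{\,\bK_x(1)}
\]
is therefore independent of $g$. The maps $1\otimes\alpha_x$ define an $R$-linear isomorphism $W(\pi)\to W(\pi')$. It commutes with $\cW$, because $\cW$ commutes with $G$ and so does not change the groups $\bK_x$.

Apply all linear forms on $H_x$ to \eqref{e:relation}. This turns it into a family of relations $\sum_{x'}v_{x'}=0$, with $v_{x'}\in\pi^{\bK_{x'}(1)}$ and $\dist(x,x')\leq s_0$. For such $x'$ we have $\bK_{x'}=gg_{x'}\bK(gg_{x'})^{-1}$ with $g_{x'}\in B_{s_0}$. After translation by $g^{-1}$, each of these is a relation of length at most $s_0$. It holds if and only if $\sum_{x'}\alpha_{x'}(v_{x'})=0$.
\end{proof}

\subsection{Cuspidal types and Serre weights}
It remains to choose $\chi$ so that $W(\pi)$ is non-zero.

\begin{lemm}\label{l:dimension}
Let $\pi$ be an admissible representation of $G$ which is injective as a smooth representation of $\bK$. Then $\dim_{\kbar}W(\pi)_{\iota,a}=\dim_\F\Hom_{\bK}(\overline\Theta_\chi,\pi)$ for all $\iota$ and all $a\in A_\iota$.
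\end{lemm}

\begin{proof}
The $x$ with $a=-b_\iota q^{t(x)}$ form one $G$-orbit. So $W(\pi)_{\iota,a}=((\sigma_x)_\iota\otimes\pi)^{\bK_x}$ for any such $x$. By injectivity, the dimension of this space depends only on the Jordan--H\"older factors of $(\sigma_x)_\iota$. These are given by Lemma~\ref{l:split}(3) and Proposition~\ref{p:middle}.
\end{proof}

\begin{lemm}\label{l:choose}
Every $(e+1)n$-deep Serre weight is a Jordan--H\"older factor of $\overline\Theta_\chi$ for some generic $\chi$.
\end{lemm}

\begin{proof}
Fix an embedding $k_n\subseteq\F$. Write the weight as $F(\lambda)$, where $\lambda_i\in\Z^n$ is the $p$-restricted weight at the embedding $x\mapsto x^{p^i}$ of $k$. Put
\[
b=\sum_{i=0}^{f-1}\sum_{j=1}^np^iq^{j-1}\big(\lambda_{i,j}-(p-1)\eta_j\big).
\]
For every Weyl element $s$, the weight $F(\lambda)$ is an outer Jordan--H\"older factor of the reduction of the Deligne--Lusztig representation $R_s(\lambda-(p-1)\eta)$ \cite[Theorem 5.4]{LLLMb}. For a suitable $s$, this is the cuspidal representation attached to the Teichm\"uller lift of $x\mapsto x^b$. Genericity is stable under inversion, so it suffices to show that this character is generic.

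Write $\lambda_{i,j}+\eta_j=\xi_{i,j}+p\zeta_{i,j}$ with $0\leq\xi_{i,j}<p$, and put $\kappa_{i,j}=\zeta_{i,j}-\eta_j$. Index these numbers by $m=i+f(j-1)\in\Z/nf$. Then $b\equiv\sum_mp^m(\xi_m+\kappa_{m-1})$ modulo $N$. For $j\neq j'$, depth gives
\[
(e+1)n<|\xi_{i,j}-\xi_{i,j'}|<p-(e+1)n.
\]
Also $|\kappa_{i,j}-\kappa_{i,j'}|\leq n-1$, because $\zeta_{i,j}-\zeta_{i,j+1}\in\{0,1\}$.

Put $\delta=en+1$. For every $r$ and every $t\not\equiv0$ modulo $n$, we deduce that
\[
p^rb(q^t-1)\equiv\sum_{m=0}^{nf-1}c_mp^m\pmod N\qquad\text{with}\quad\delta+1\leq|c_m|\leq p-1-\delta .
\]
The absolute value of this sum is at most $N-\delta N/(p-1)$. It is at least
\[
(\delta+1)p^{nf-1}-(p-1-\delta)\frac{p^{nf-1}-1}{p-1}=\frac{\delta N}{p-1}+1 .
\]
Hence $|A_\iota|=n$ and $(p-1)\gamma\geq\delta N>enN$.
\end{proof}

\section{Mod $p$ local-global compatibility}
In this section we apply the local results to Hecke eigenspaces, and then give the two counterexamples.

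\subsection{The space of algebraic automorphic forms}\label{ss:forms}
A \emph{global datum} for $K$ consists of the following.
\begin{itemize}
\item A CM field $F$, a place $w$ of $F$ such that $v=w|_{F^+}$ splits in $F$, and an isomorphism $F_w\cong K$.
\item The unitary group $G_n$ over $F^+$ of a totally definite hermitian space of dimension $n$ over $F$. We identify $G_n(F^+_v)$ with $G$ by means of $w$.
\item A compact open subgroup $U^v\subset G_n(\bA_{F^+}^{\infty,v})$ such that $\bK U^v$ is sufficiently small. This means that its conjugates meet $G_n(F^+)$ in groups of order prime to $p$.
\item A finite-dimensional smooth $\F$-representation $V'$ of $U^v$.
\item A continuous semisimple representation $\rbar:G_F\to\GL_n(\F)$.
\item A set $\cP$ of places of $F$, split over $F^+$ and prime to $p$, which contains all but finitely many such places. We require that at these places $U^v$ is maximal and acts trivially on $V'$, and that $\rbar$ is unramified.
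\end{itemize}
Let $S(U^v,V')$ be the space of locally constant functions $\phi:G_n(F^+)\backslash G_n(\bA^\infty_{F^+})\to V'$ with $\phi(gg')=g'^{-1}\phi(g)$ for $g'\in U^v$. It is an admissible representation of $G$. It is injective as a smooth representation of $\bK$, since the level is sufficiently small.

The polynomial algebra $\bT$ over $\cO$ on the usual Hecke operators $T^{(j)}_{w'}$, $w'\in\cP$, acts on this space. Put
\[
P_{w'}(X)=\sum_{j=0}^n(-1)^j(\mathbf Nw')^{j(j-1)/2}\,T^{(j)}_{w'}X^j .
\]
As in \cite{PQ}, let $\fm\subset\bT$ be the maximal ideal modulo which $P_{w'}(X)=\det(1-\rbar^\vee(\mathrm{Frob}_{w'})X)$ for all $w'\in\cP$. Here $\mathrm{Frob}_{w'}$ is a geometric Frobenius. We set
\[
\Pi(\rbar)=S(U^v,V')[\fm],\qquad\rhobar=\rbar|_{G_{F_w}} .
\]

\subsection{Shimura varieties and Kisin modules}\label{ss:shimura}
Fix a global datum. Let $U'\subseteq U^v$ be an open normal subgroup which acts trivially on $V'$ and is maximal at $\cP$, and put
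\[
\cS=G_n(F^+)\backslash G_n(\bA_{F^+}^\infty)/U' .
\]
This is a finite union of quotients of $G$ by cocompact lattices. In such a lattice, only finitely many conjugacy classes move some $x\in\cV$ by at most $2$. After shrinking $U'$ we may therefore assume that $\cS$ is small. We have $S(U^v,V')=(\cA\otimes V')^{U^v}$.

As in \cite{Sch}, we reach Galois representations through $p$-adic uniformization. Let $G'_n$ be the inner form of $G_n$ which is $D^\times$ at $v$, has signature $(1,n-1)$ at one real place, and agrees with $G_n$ elsewhere. It is the unitary group of a division algebra. Let $\mathrm{Sh}$ be its Shimura variety of level $(1+\fm_D)U'$, for the cocharacter $z\mapsto\mathrm{diag}(z/\overline z,1,\dots,1)$ at that real place. This is a smooth projective variety of dimension $d$ over $F$. We use two known results.

\begin{itemize}
\item[(S1)] The analytification of $\mathrm{Sh}_{\breve K}$ is $X=\cS\times^G\cM_1$. This identification respects the Weil descent data and the actions of $k_n^\times$, $U^v/U'$ and $\bT$.
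\item[(S2)] Let $\lambda:\bT\to\overline\Q_p$ be a system of eigenvalues, and $\widetilde\chi$ the Teichm\"uller lift of $\chi$. Then there is an integer $a$ such that, for almost all $w'\in\cP$, the determinant of $1-\mathrm{Frob}_{w'}X$ on $\sum_i(-1)^iH^i_{\et}(\mathrm{Sh}_{\overline F},\overline\Q_p)^{\widetilde\chi}[\lambda]$ is $\lambda(P_{w'}(X))^a$.
\end{itemize}

Statement (S1) is due to Varshavsky \cite{Var}; see also \cite[Chapter 6]{RZ}. It is stated there for the similitude group, and one passes to a fiber of the multiplier map. Statement (S2) is Kottwitz's theorem for unitary groups of division algebras \cite[Theorem 1]{Kot}. He works with rational similitudes. The geometric input of his proof is the fixed point formula, which holds for the present datum of abelian type by \cite{KSZ}.

There is one normalization. Composing the action of $G$ on $\fM$ with $g\mapsto{}^tg^{-1}$ exchanges the standard representation of the dual group with its dual. We fix the action for which the standard representation occurs, as written in (S2). This choice is local, and is the same for all global data.

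\begin{prop}\label{p:global}
Assume that $\chi$ is generic, and that some Jordan--H\"older factor of $\overline\Theta_\chi$ embeds in $\Pi(\rbar)|_{\bK}$. Then there is a Kisin module $M(\rbar)$ of height $\leq h$ with the following properties.
\begin{enumerate}
\item There is a $\cW$-equivariant isomorphism $M(\rbar)/u\cong W(\Pi(\rbar))$ which identifies $\cR(M(\rbar))$ with $\cR(\Pi(\rbar))$.
\item $T(M(\rbar))$ is the restriction of a representation of $G_F$ whose Jordan--H\"older factors are all factors of $\rbar^\vee$.
\item The Jordan--H\"older factors $\rho_i$ of $\rhobar^\vee$ are pairwise non-isomorphic, and $\rho_i\not\cong\rho_j\otimes\omega$ for all $i,j$. Each $\rho_i$ occurs in $T(M(\rbar))$.
\end{enumerate}
\end{prop}

\begin{proof}
The group $U^v/U'$ and the algebra $\bT$ act on $\fX$ by finite \'etale correspondences. They therefore act on the Kisin module $M=M_\cS$, compatibly with $M/u=W(\cA)$. Put
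\[
M(\rbar)=(M\otimes_\F V')^{U^v}[\fm].
\]
This is the common kernel of the operators $g-1$, for $g\in U^v$, and of the elements of $\fm$. Since $M$ has finite rank, finitely many of these operators cut out the common kernel, both on $M\otimes V'$ and on its reduction modulo $u$. By Lemma~\ref{l:strict}(1) and the left exactness of $W$,
\[
M(\rbar)/u=W(\cA\otimes V')^{U^v}[\fm]=W(\Pi(\rbar)).
\]
As $M(\rbar)$ is saturated, $\cR(M(\rbar))$ is the intersection of $\cR(M\otimes V')$ with $W(\Pi(\rbar))^{h+2}$. So (1) follows from Theorem~\ref{t:local}(1).

By Proposition~\ref{p:middle} and (S1), $T(M)=H^d_{\et}(\mathrm{Sh}_{\overline F},\F)^\chi$, and the $\chi$-part vanishes in the other degrees. Hence the $\widetilde\chi$-part of the cohomology with coefficients in $\cO$ is free, lies in degree $d$, and reduces to $T(M)$. By (S2) and the theorems of Chebotarev and Brauer--Nesbitt, the semisimplification of the $G_F$-representation $T(M_\fm)$ is a sum of copies of $\rbar^\vee$. Since $T(M(\rbar))$ is the $G_F$-stable subspace $(T(M_\fm)\otimes V')^{U^v}[\fm]$, we obtain (2).

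The representation $S(U^v,V')_\fm$ is injective over $\bK$ and contains a factor of $\overline\Theta_\chi$. By Lemma~\ref{l:dimension}, $W(S(U^v,V')_\fm)_{\iota,a}\neq0$ for all $a\in A_\iota$. A power of $\fm$ kills this space, so its $\fm$-torsion $(M(\rbar)/u)_{\iota,a}$ is non-zero. Lemma~\ref{l:dimension} also shows that the spaces $(M_\fm/u)_{\iota,a}=W(\cA_\fm)_{\iota,a}$ with $a\in A_\iota$ all have the same dimension. Now (3) is Lemma~\ref{l:multfree}, applied to $M_\fm$ and to $M(\rbar)\subseteq M_\fm\otimes V'$.
\end{proof}

\subsection{Main results}

\begin{theo}\label{t:main}
Consider two global data for $K$, with Galois representations $\rbar$ and $\rbar'$. Assume that
\begin{itemize}
\item $\Pi(\rbar)|_{\bK}$ contains an $(e+1)n$-deep Serre weight;
\item $\Pi(\rbar)$ and $\Pi(\rbar')$ are $(en(n-1)+1)$-equivalent.
\end{itemize}
Then $\rhobar^{\mathrm{ss}}\cong\rhobar'^{\,\mathrm{ss}}$. If $\rbar$ and $\rbar'$ are irreducible, then $\rhobar\cong\rhobar'$.
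\end{theo}

\begin{proof}
The equivalence commutes with $\bK$, so the Serre weight also embeds in $\Pi(\rbar')$. Choose $\chi$ by Lemma~\ref{l:choose}. Then Proposition~\ref{p:global} applies to both data. By its first part and Theorem~\ref{t:local}(2), there is a $\cW$-equivariant isomorphism $M(\rbar)/u\cong M(\rbar')/u$ which matches the spaces $\cR$. Proposition~\ref{p:reconstruct} lifts it to the Kisin modules. We obtain a $W_{K_\infty}$-equivariant isomorphism
\[
\theta:T:=T(M(\rbar))\xrightarrow{\ \sim\ }T':=T(M(\rbar')).
\]
By Proposition~\ref{p:global}(2) and (3), $(\rhobar^\vee)^{\mathrm{ss}}$ is the sum of the distinct Jordan--H\"older factors of $T$. The same holds for $\rhobar'$ and $T'$. This proves the first assertion.

Since $p>n$, the factors $\rho_i$ have images of order prime to $p$. So the representations $\Hom_\F(\rho_j,\rho_i)$ are semisimple. By Proposition~\ref{p:global}(3), $\omega$ is then not a Jordan--H\"older factor of the $G_K$-representation $\Hom_\F(T,T')$. Lemma~\ref{l:restrict} shows that $\theta$ is $G_K$-equivariant.

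Suppose that $\rbar$ and $\rbar'$ are irreducible. By Proposition~\ref{p:global}(2), $T$ is a successive extension of copies of $\rhobar^\vee$, and $T'$ is a successive extension of copies of $\rhobar'^{\,\vee}$. Lemma~\ref{l:extension} gives $\rhobar\cong\rhobar'$.
\end{proof}

One may replace $V'$ by a sum of copies of itself. It is therefore enough that some non-zero multiples of $\Pi(\rbar)$ and $\Pi(\rbar')$ be equivalent.

\begin{coro}\label{c:level}
Assume that $\rbar,\rbar'$ are irreducible and that $\Pi(\rbar)|_{\bK}$ contains an $(e+1)n$-deep Serre weight. Put $m=en(n-1)+2$. Then $\rhobar\cong\rhobar'$ in each of the following cases.
\begin{enumerate}
\item There is a linear bijection $\alpha:\Pi(\rbar)^{\bK(m)}\to\Pi(\rbar')^{\bK(m)}$ such that $\alpha(gv)=g\alpha(v)$ whenever $g\in G$ and both $v$ and $gv$ are fixed by $\bK(m)$.
\item The subspaces $\Pi(\rbar)^{\bK(1)}$ and $\Pi(\rbar')^{\bK(1)}$ generate isomorphic representations of $G$.
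\end{enumerate}
\end{coro}

\begin{proof}
For $g\in B_{s_0}$ we have $g^{-1}\bK(s_0+1)g\subseteq\bK(1)$. So $g\,\Pi(\rbar)^{\bK(1)}\subseteq\Pi(\rbar)^{\bK(m)}$. In both cases, restriction to the $\bK(1)$-invariants is therefore an $s_0$-equivalence.
\end{proof}

\subsection{Counterexamples}
Let $K=\Q_p$ and $p\nmid2n$. By \cite[Corollary A.7]{EG14} and \cite[Theorem 6.4.4]{EG23}, every $\rhobar$ comes from a global datum with $V'=\F$ and $\Pi(\rbar)\neq0$. One can arrange that $p$ splits completely in $F$, that $\rbar$ is unramified outside $p$ and restricts to $\rhobar$ at a place above each $p$-adic place of $F^+$, and that $\rbar$ satisfies the Taylor--Wiles hypotheses.

In each example we find a representation $\pi_0$ such that the relevant subrepresentations for two such data are $\pi_0^{\oplus a}$ and $\pi_0^{\oplus a'}$, with $a,a'>0$. They become isomorphic after replacing the coefficients by $\F^{a'}$ and $\F^a$ respectively.

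\begin{prop}\label{p:ex1}
Let $n=2$ and $p\geq5$. Let $\rhobar$ be a tr\`es ramifi\'ee extension of $1$ by $\omega$, globalized as above. Then $\Pi(\rbar)^{\bK(1)}$ generates a sum of copies of the Steinberg representation $\mathrm{St}$. The Kummer classes of $p$ and $p(1+p)$ give two non-isomorphic $\rhobar$ of this kind.
\end{prop}

\begin{proof}
Consider an automorphic representation which contributes to the $\cO$-valued forms of level $\bK(1)U^v$, localized at $\fm$. By classical local-global compatibility it gives a potentially semistable lift of $\rhobar$ of tame type and weight two. A tr\`es ramifi\'ee representation has no tamely potentially Barsotti--Tate lift \cite[Appendix A]{CEGS}. So the local component at $v$ is $\mathrm{St}\otimes\psi\circ\det$ with $\psi$ tame. Comparing with $\rhobar^{\mathrm{ss}}$ gives $\overline\psi=1$, because $\omega^2\neq1$. Thus $\psi$ is unramified.

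The Steinberg representation of $\GL_2(\F_p)$ is irreducible and projective modulo $p$. Hence $\Pi(\rbar)^{\bK(1)}$ is a sum of copies of it, and is generated by the Iwahori invariants $\Pi(\rbar)^I$. The element $\Xi=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$ acts on the Iwahori line of $\mathrm{St}\otimes\psi\circ\det$ by $-\psi(p)$. So its only eigenvalue on $\Pi(\rbar)^I$ is $-1$. The central element $\Xi^2$ acts by a scalar: by Chebotarev, the center acts through a finite group generated by the $T^{(2)}_{w'}$. It follows that $\Xi=-1$ on $\Pi(\rbar)^I$.

Now $\mathrm{St}$ is generated by the oriented edges of the tree, subject to two relations: opposite edges sum to zero, and the edges leaving a vertex sum to zero. Every vector of $\Pi(\rbar)^I$ satisfies both. So $\Pi(\rbar)^{\bK(1)}$ generates a quotient of a sum of copies of the irreducible representation $\mathrm{St}$. The last assertion holds because the two classes are not proportional.
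\end{proof}

\begin{prop}\label{p:ex2}
Let $n=3$, and let $\sigma$ be a sufficiently deep Serre weight in the upper alcove. There are an irreducible principal series $\pi_0$ and infinitely many non-isomorphic, ordinary, maximally non-split $\rhobar$ over $\overline\F_p$ with the following property. For a globalization as above, $\Pi(\rbar)$ contains $\sigma$, and $\Pi(\rbar)^{I(1)}$ generates a sum of copies of $\pi_0$.
\end{prop}

\begin{proof}
Under our global hypotheses and for generic $\rhobar$, the weights in the $\bK$-socle of $\Pi(\rbar)$ correspond to the irreducible components of the reduced Emerton--Gee stack which contain $\rhobar$. This is the main theorem of \cite{LLLMa}. The component which corresponds to $\sigma$ has dimension $3$. It has a dense open substack $\mathcal U$ which meets no other component and consists of maximally non-split ordinary representations. Their diagonal characters have fixed restrictions to inertia, and their unramified parts define a morphism $\mathcal U\to\mathbf G_m^3$ \cite[\S\S5.5, 6.5]{EG23}.

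A non-empty fiber of this morphism has dimension at least $0$. Each of its points has dimension at most $-1$, because of the scalar automorphisms. So the fiber contains infinitely many isomorphism classes, all with the same semisimplification. Let $\rhobar$ be one of them, and $\pi=\Pi(\rbar)$. The $\bK$-socle of $\pi$ is $\sigma^{\oplus a}$ with $a>0$.

We claim that the Hecke operators $T_1,T_2,T_3$ at $v$ act on $\Hom_{\bK}(\sigma,\pi)$ by non-zero scalars which depend only on $\rhobar^{\mathrm{ss}}$. They are invertible, since otherwise weight cycling \cite{EGH} produces a second weight in the socle. Hence $\Hom_{\bK}(\sigma,\pi)$ embeds Hecke-equivariantly in $H\otimes\F$. Here $H$ is the ordinary part, localized at $\fm$, of the $\cO$-valued forms of level $\bK U^v$ in the algebraic weight corresponding to $\sigma$.

Each eigenform in $H[1/p]$ gives an ordinary crystalline lift $\rho$ of $\rhobar$. On inertia its diagonal characters $\psi_j$ are fixed powers of the cyclotomic character, distinct modulo $p$. The normalized operator $T_i$ acts on the eigenform by a fixed monomial in the $\psi_j(p)$ \cite[\S\S4.4, 4.5]{EGH}. Choose $g_0$ in inertia which separates the $\overline\psi_j$. Then $\psi_j(g)$ is a fixed $\cO$-linear combination of the traces of $\rho(g)$, $\rho(gg_0)$ and $\rho(gg_0^2)$. By Chebotarev, these traces are given by elements of the image of $\bT$ in $\mathrm{End}(H)$. So $T_i$ lies in this image, and acts on the $\fm$-torsion by the same monomial in the $\overline\psi_j(p)$. This proves the claim.

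By \cite[Theorems 1.1 and 3.1]{Her}, the quotient of the compact induction of $\sigma$ by these eigenvalues is an irreducible principal series $\pi_0$. Hence $\pi_0^{\oplus a}\subseteq\pi$, and this subrepresentation has a $6a$-dimensional space of $I(1)$-invariants. On the other hand, the injective envelope of $\sigma$ over $\GL_3(\F_p)$ has dimension $6p^3$, as $\sigma$ is deep in the upper alcove \cite{Hum}. So $\sigma$ has multiplicity $6$ in $\mathrm{Ind}_{I(1)}^{\bK}1$, and
\[
\dim\pi^{I(1)}=\dim\Hom_{\bK}(\mathrm{Ind}_{I(1)}^{\bK}1,\pi)\leq6a .
\]
Thus $\pi^{I(1)}$ lies in $\pi_0^{\oplus a}$ and generates it.
\end{proof}

\end{document}
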